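\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dG}{d\Gamma}
\newcommand{\cT}{\mathcal T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\hH}{\widehat H}
\newcommand{\tr}{\mathrm{tr}}

\begin{document}

\title{The large-$Z$ behaviour of atomic oscillator strengths}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how a neutral atom of large nuclear charge $Z$, described by the many-body Schr\"odinger operator, responds to a weak external field. With excitation energies measured in units of $Z$, the distribution of oscillator strength converges to the one given by the Vlasov--Poisson equation linearised about the Thomas--Fermi atom. Thus the random phase approximation is exact to leading order. We deduce Bloch's rule of 1933: the mean excitation energy, divided by $Z$, has a finite and positive limit.
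\end{abstract}

\maketitle

\section{Introduction and results}

We describe a neutral atom of nuclear charge $Z\in\mathbb N$ by the operator
\[
H_Z=\sum_{i=1}^Z\Big(-\Delta_i-\frac Z{|x_i|}\Big)+\sum_{i<j}\frac1{|x_i-x_j|}
\quad\text{on}\quad\bigwedge^ZL^2(\R^3;\mathbb C^2).
\]
The bottom $E_Z$ of its spectrum is an eigenvalue. We let $\psi$ be any normalised ground state; it need not be unique. Let $f$ be a smooth real function on $\R^3$ whose derivatives of every positive order are bounded, and put $F=\sum_if(Z^{1/3}x_i)$. The linear response of the atom to the potential $F$ is encoded in the measure
\[
\nu_Z^f(S)=Z^{-5/3}\Big\langle F\psi,(H_Z-E_Z)\,1_S\Big(\frac{H_Z-E_Z}Z\Big)F\psi\Big\rangle,\qquad S\subset[0,\infty).
\]
If $f(x)=n\cdot x$ with a unit vector $n$, we write $\nu_Z$. This is a probability measure, and $Z\nu_Z$ is the distribution of dipole oscillator strength, that is, the photoabsorption spectrum. The \emph{mean excitation energy} $I(Z)$ is defined by
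\[
\ln I(Z)=\int\ln(Z\omega)\,d\nu_Z(\omega).
\]
It is the atomic parameter in Bethe's formula for the stopping power of matter \cite{Be}.

Bloch \cite{Bl} predicted from a hydrodynamic model that $I(Z)$ is proportional to $Z$. Later work in physics developed that model \cite{BWF}, and also its collisionless counterpart, the semiclassical random phase approximation \cite{KLS}. The static theory of large atoms has a rigorous basis: see \cite{LS,Li} for the leading order, \cite{So} for its pseudo-relativistic version, and \cite{FS94,IS,Iv12} for the corrections. As far as we know, there is no such result for the response, and not even the order of magnitude of $I(Z)$ has been proved.

The closest results concern other settings. Bosonised dynamics has been derived for a Fermi gas on a torus with a regular interaction \cite{BNPSS}, and plasmons have been analysed for an effective Hamiltonian of the electron gas \cite{CHN}. Derivations of mean-field dynamics such as \cite{NS,BPS} treat perturbations of macroscopic size. They do not control the derivative at zero field, which is what $\nu_Z^f$ measures.

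We now define the limit. Let $w(x)=|x|^{-1}$. Let
\[
\varphi=w-w*\rho,\qquad\rho=\varphi^{3/2}/(3\pi^2),\qquad\textstyle\int\rho=1,
\]
be the Thomas--Fermi potential and density of the neutral atom of charge one. Away from the origin $\varphi$ is smooth and comparable to $\min(|x|^{-1},|x|^{-4})$, and $|\partial^\alpha\varphi|\le C_\alpha|x|^{-|\alpha|}\varphi$; see \cite{LS,Li}. Put $e(x,\xi)=|\xi|^2-\varphi(x)$. The Fermi surface $\Sigma=\{e=0\}$ carries the measure $d\sigma=2(2\pi)^{-3}\delta(e)\,dx\,d\xi$. For functions $u$ on $\Sigma$ set
\[
\rho[u](x)=\frac2{(2\pi)^3}\int u\,\delta(e)\,d\xi,\qquad Gu=u+w*\rho[u],\qquad
\cT=2\xi\cdot\nabla_x+\nabla\varphi\cdot\nabla_\xi .
\]
The linearised Vlasov--Poisson equation for a displacement $u$ of the Fermi surface is
\[
\partial_tu=-\cA u,\qquad\cA=\cT G.
\]
Let $\cV$ be $L^2(\Sigma)$ with the equivalent inner product $(u,v)_\cV=\frac12\int\bar u\,Gv\,d\sigma$. Then $\cA$ is skew-adjoint in $\cV$ (Appendix~\ref{appB}). Let $\nu^f$ be the spectral measure of $|\cA|$ in the vector $\cT f=2\xi\cdot\nabla f$. We write $\nu$ when $f=n\cdot x$.

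\begin{thm}\label{thm1}
For every $f$ as above and every choice of ground states, $\nu_Z^f$ converges weakly to $\nu^f$ as $Z\to\infty$.
\end{thm}

\begin{thm}[Bloch's rule]\label{thm2}
The function $\ln\omega$ is $\nu$-integrable, and
\[
\lim_{Z\to\infty}\frac{I(Z)}Z=\exp\int\ln\omega\,d\nu(\omega)\in(0,\infty).
\]
Moreover, there are $C,\delta>0$ such that
\[
\nu_Z([0,\kappa])\le C\kappa\quad(\kappa\ge Z^{-\delta}),\qquad
\nu_Z([\Lambda,\infty))\le C\Lambda^{-3/4}\quad(\Lambda\ge1).
\]
\end{thm}

We do not evaluate Bloch's constant numerically, and we do not treat relativistic kinetic energy. The proofs rest on three known estimates, stated in Section~\ref{red}.

\section{Organisation of the paper}

In outline, our proof resembles the scheme that S\o rensen \cite{So} used for the ground state energy. There one first reduces to a one-particle operator and then divides space into three zones. The zones that do not contribute to leading order are handled by rough inequalities, and semiclassical analysis is needed in only one of them. Here we divide the \emph{observable} into zones. We also keep the positive terms left over by the one-particle reduction, since they control the fluctuations.

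Section~\ref{red} contains the reduction. In Section~\ref{loc} we localise in space and in energy, and count particle--hole excitations. Section~\ref{err} is the main step. We compute the time derivative of a localised one-body observable and show that the collision term is $o(Z^{-2/3})$ relative to the other terms, on all states of low energy. This is exactly the accuracy that linear response requires. The idea of bounding particle--hole operators by the kinetic excitation energy, one energy window at a time, comes from work on the correlation energy, in particular \cite{HPR}.

The zone near the nucleus governs high frequencies. We treat it in Section~\ref{inner} with the Lieb--Thirring inequality and a sum rule. The intermediary zone gives the Vlasov equation and Theorem~\ref{thm1} (Section~\ref{inter}). The outer zone governs low frequencies and gives Theorem~\ref{thm2} (Section~\ref{outer}). The appendices contain the one-particle estimates and the facts about $\cA$.

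\section{Reduction to a one-particle problem}\label{red}

Put $N=Z$ and $\hbar=Z^{-1/3}$, and assume from now on that $\hbar$ is small. With lengths in units of $Z^{-1/3}$ and energies in units of $Z^{4/3}$, the Hamiltonian becomes
\[
H=\sum_i\big(-\hbar^2\Delta_i-w(x_i)\big)+\frac1N\sum_{i<j}w(x_i-x_j).
\]
Let $E=\inf\sigma(H)$, $\hH=H-E$ and $\Omega=\hH/\hbar$. For a one-particle operator $A$ write $\dG(A)=\sum_iA_i$ and
\[
V(A)=(N\hbar^2)^{-1/2}\,\hH^{1/2}\,\dG(A)\psi .
\]
Then $\nu_Z^f$ is the spectral measure of $\Omega$ in $V(f)$, and
\begin{equation}\label{fsum}
\|V(f)\|^2=N^{-1}\int|\nabla f|^2\rho_\psi .
\end{equation}
For a normalised state $\eta$ we write $\gamma$ for its one-particle density matrix, $\rho_\eta$ for its density, and $\langle\cdot\rangle_\eta$ for expectations. The Lieb--Thirring inequality gives
\begin{equation}\label{LT}
\hbar^2\int\rho_\eta^{5/3}\lesssim\Tr(-\hbar^2\Delta\gamma)\lesssim N+\langle\hH\rangle_\eta .
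\end{equation}
In the state $\psi$, the attraction and the repulsion are also $O(N)$.

Let $D(g)=\frac12\iint g(x)w(x-y)g(y)$, and define
\[
h=-\hbar^2\Delta-\varphi,\quad P_\tau=1(h<-\tau),\quad P=P_0,\quad Q=1-P,\quad
\rho_\tau=\frac{(\varphi-\tau)_+^{3/2}}{3\pi^2}.
\]
We use the following known results.

\smallskip
\noindent\textbf{(A)} \emph{There is $a\in(0,1/8]$ such that, uniformly in $0\le\tau\le\hbar$,}
\[
\Tr P_\tau=N\int\rho_\tau+O(\hbar^{-2}),\qquad D(\rho_{P_\tau}-N\rho_\tau)=O(\hbar^{-4+a}).
\]
These are estimates behind the Dirac--Schwinger term. The gain $\hbar^a$ comes from the aperiodicity of the classical flow. See Fefferman and Seco \cite{FS93,FS95} for $\tau=0$, and Ivrii \cite[Section 4]{Iv12} for a variable spectral parameter.

\smallskip
\noindent\textbf{(B)} \emph{For $M^{-1}\le|x|\le M$ and $|z|\le M$, the kernel of $P$ satisfies}
\[
P\big(x+\tfrac{\hbar z}2,x-\tfrac{\hbar z}2\big)=(2\pi\hbar)^{-3}\int_{|\xi|^2<\varphi(x)}e^{iz\cdot\xi}\,d\xi+O(M^C\hbar^{-2}).
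\]
This is the sharp local Weyl law in the classically allowed region \cite[Chapters 4, 5]{Iv19}. The dependence on $M$ follows by rescaling the ball $B(x,|x|/2)$.

\smallskip
\noindent\textbf{(C)} \emph{For a finite-rank projection $\Pi$, let $X(\Pi)=\frac12\iint w(x-y)|\Pi(x,y)|^2$. Then}
\[
\Big\langle\sum_{i<j}w(x_i-x_j)\Big\rangle_\eta\ge D(\rho_\eta)-X(\Pi)
-C\|\rho_\eta+\rho_\Pi\|_{5/3}^{5/6}\,\|\rho_\eta+\rho_\Pi\|_1^{1/4}\big(\Tr\gamma(1-\Pi)\big)^{1/4}.
\]
This is the correlation inequality of Graf and Solovej \cite{GS}, with their parameter equal to $1/12$.

\smallskip
The kinetic excitation energy of $\eta$ is
\[
\cK=\Tr h(\gamma-P)=\Tr|h|\big(Q\gamma Q+P(1-\gamma)P\big)\ge0 .
\]

\begin{prop}\label{coer}
For every normalised $\eta$ in the form domain of $H$,
\[
\cK+N^{-1}D(\rho_\eta-N\rho)\lesssim\langle\hH\rangle_\eta+\hbar^{-1+a}.
\]
\end{prop}

\begin{proof}
The decay of $\varphi$ gives $\int(\rho-\rho_\tau)\asymp\tau^{3/4}$ and $D(\rho-\rho_\tau)\lesssim\|\rho-\rho_\tau\|_{6/5}^2\lesssim\tau^{7/4}$. Take $\Pi=P_\tau$ with $\tau=C_0\hbar^{4/3}$ and $C_0$ large. By (A),
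\[
0\le N-\Tr\Pi\lesssim\hbar^{-2},\quad\Tr h(\Pi-P)\lesssim\hbar^{-2/3},\quad N^{-1}D(\rho_\Pi-N\rho)\lesssim\hbar^{-1+a}.
\]
The ground state energy does not increase when electrons are added. The Slater determinant of $\Pi$ therefore gives
\[
E\le\Tr hP-ND(\rho)-N^{-1}X(\Pi)+C\hbar^{-1+a}.
\]
Next, by (A),
\[
\Tr\gamma(1-\Pi)\le N-\Tr\Pi+\Tr(P-P_\hbar)+\cK/\hbar\lesssim\hbar^{-9/4}+\cK/\hbar .
\]
Also $\|\rho_\Pi\|_{5/3}\lesssim N$, by the Lieb--Thirring inequality and $\Tr h\Pi\le0$. We insert these bounds and \eqref{LT} into (C), and subtract the upper bound on $E$. This yields
\[
\cK+N^{-1}D(\rho_\eta-N\rho)\le\langle\hH\rangle_\eta+C\hbar^{-1+a}
+C\Big(1+\frac{\langle\hH\rangle_\eta}N\Big)^{1/2}\big(\hbar^{-13/16}+\hbar^{-1/2}\cK^{1/4}\big).
\]
Young's inequality finishes the proof.
\end{proof}

We say that a normalised $\eta$ has \emph{low energy} if $\langle\hH\rangle_\eta\le\hbar^{-1+a}$.

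\begin{lemma}\label{var}
Let $f$ be real, vanish at infinity, and satisfy $\|\nabla f\|_2+\|\nabla f\|_\infty\le1$. Put $Y=\dG(f)-N\int f\rho$. If $\eta$ has low energy, then $\|Y\eta\|^2\lesssim\hbar^{-4+a}$.
\end{lemma}

\begin{proof}
By Proposition~\ref{coer}, $\langle Y\rangle^2\lesssim N(\langle\hH\rangle+\hbar^{-1+a})$ in every state. Choose $\chi\in C_0^\infty(\R)$ with $\sum_{k\in\mathbb Z}\chi(t-k)^2=1$. Apply the bound to each normalised piece $\chi(N^{-1/2}Y-k)\eta$. On each piece $Y$ is constant up to $O(N^{1/2})$, and the total IMS localisation error is $O(\hbar^2)$. Summing over $k$ gives
\[
\|Y\eta\|^2\lesssim N\big(\langle\hH\rangle_\eta+\hbar^{-1+a}\big)+N.\qedhere
\]
\end{proof}

\section{Localisation in space and in energy}\label{loc}

Let $2\le M\le\hbar^{-\delta_0}$, where $\delta_0>0$ is a small absolute constant. Put
\[
\cS=\{M^{-1}\le|x|\le M\},\qquad\cS'=\{(4M)^{-1}\le|x|\le4M\}.
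\]
We write $A\prec B$ if $A\le C(M|\ln\hbar|)^CB$. The letter $c$ denotes a positive absolute constant, which may decrease from line to line. Spin variables are suppressed.

\subsection*{Particles and holes}
Choose $k_0$ with $\frac12<2^{k_0}\hbar\le1$. Let $J$ run through the intervals
\[
[0,\hbar),\qquad[2^{k-1}\hbar,2^k\hbar)\ \ (1\le k\le k_0),\qquad[2^{k_0}\hbar,\infty),
\]
to which we assign the energies $\epsilon=\hbar$, $2^k\hbar$ and $1$, respectively. The projections $\pi=Q1_J(|h|)$ are the \emph{particle windows}, and the projections $\pi=P1_J(|h|)$ are the \emph{hole windows}. There are $O(|\ln\hbar|)$ windows. We show in Appendix~\ref{appA} that all of them, except the top particle window, satisfy
\begin{equation}\label{win}
\|\pi\delta_x\|^2\prec N\epsilon_\pi\qquad(x\in\cS').
\end{equation}

On Fock space put $a_\pi(u)=a(\pi u)$ for a particle window and $a_\pi(u)=a^*(\pi u)$ for a hole window. These operators all anticommute with each other. Let $a_+(u)=a(Qu)$ and $a_-(u)=a^*(Pu)$. We write $a_\pi(x)$ and $a_\pm(x)$ when $u=\delta_x$, so that $a(x)=a_+(x)+a_-(x)^*$.

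\begin{lemma}\label{count}
Let $\eta$ have low energy, and put $n_\pi=\int_{\cS'}\|a_\pi(x)\eta\|^2dx$. Then
\begin{equation}\label{exc}
\epsilon_\pi n_\pi\prec\hbar^{-1+c}\ \text{ for all }\pi,\qquad
\|1_{\cS'}(\gamma-P)1_{\cS'}\|_\tr\prec\hbar^{-2+c}.
\end{equation}
\end{lemma}

\begin{proof}
Except for the two lowest windows, $\epsilon_\pi n_\pi\le2\cK$, and Proposition~\ref{coer} applies. Let $\chi\ge0$ be smooth, equal to $1$ on $\cS'$, and supported in the corresponding shell with $2M$ in place of $M$. Bounds already obtained may be used on that larger shell.

Take $\tau=\hbar^{1+a/2}$. The expected number of holes below $-\tau$ is at most $\cK/\tau$. By (A),
\[
\int\chi(\rho_P-\rho_{P_\tau})\prec N\tau+\hbar^{-2+a/2}.
\]
This proves the first bound for the lowest hole window.

For a particle window $\pi$ and a hole window $\pi'$ we have $\pi\gamma\pi'=-\pi(1-\gamma)\pi'$. Factor either expression into two Hilbert--Schmidt operators and use \eqref{win}. This gives
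\begin{equation}\label{offd}
\|1_{\cS'}\pi\gamma\pi'1_{\cS'}\|_\tr\prec(N\epsilon_{\pi'}n_\pi)^{1/2},\qquad
\|1_{\cS'}\pi\gamma\pi'1_{\cS'}\|_\tr\prec(N\epsilon_\pi n_{\pi'})^{1/2},
\end{equation}
where the second bound excludes the top particle window. We use the first bound if $\epsilon_{\pi'}\le\epsilon_\pi$ and $\pi$ is not the lowest particle window, and the second bound otherwise. Then only quantities already estimated occur, and we obtain $\|1_{\cS'}Q\gamma P1_{\cS'}\|_\tr\prec\hbar^{-2+c}$.

Finally,
\[
\Tr\chi Q\gamma Q=\int\chi(\rho_\eta-\rho_P)+\Tr\chi P(1-\gamma)P-2\re\Tr\chi Q\gamma P .
\]
The integral is $\prec\hbar^{-2+a/2}$, by (A) and Proposition~\ref{coer}. Hence $\int_{\cS'}\|a_+(x)\eta\|^2dx\prec\hbar^{-2+c}$. The triangle inequality now gives the bound for the lowest particle window. All four blocks of $\gamma-P$ have been estimated, so the second claim follows too.
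\end{proof}

\subsection*{Observables}
A \emph{symbol of size $M$} is a real function $b(x,\xi)=\int\beta(x,z)e^{-iz\cdot\xi}dz$, where $\beta$ is smooth, supported in $\cS\times\{|z|\le M\}$, and has derivatives up to order $30$ bounded by $M$. Its Weyl quantisation $\hat b$ has the kernel
\[
\hat b\big(x+\tfrac{\hbar z}2,x-\tfrac{\hbar z}2\big)=N\beta(x,z).
\]
A \emph{potential of size $M$} is a smooth real function of $x$ whose derivatives of orders $1$ to $30$ are bounded by $M$. The estimates below use fewer than $20$ derivatives. They therefore apply also to $\cT b$ and to Poisson brackets, with $M$ replaced by a power of $M$.

Schur's test gives $\|\hat b\|\prec1$ and $\|\hbar^{-1}[U,\hat b]\|\prec\|\nabla U\|_\infty$. Write $\{A,b\}=\nabla_\xi A\cdot\nabla_xb-\nabla_xA\cdot\nabla_\xi b$, so that $\cT b=\{e,b\}$. Taylor expansion of the kernels shows that
\begin{equation}\label{calc}
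\big\|i\hbar^{-1}[\hat A,\hat b]-\widehat{\{A,b\}}\big\|\prec\hbar .
\end{equation}
Here $A$ may be a symbol of size $M$, the function $e$, a potential $f$ of size $M$, or $2\xi\cdot\nabla f$. Both operators in \eqref{calc} have kernels supported in $\cS'\times\cS'$. Let $\langle b\rangle_0=2(2\pi)^{-3}\iint_{e<0}b$. By (B), \eqref{exc} and an integration by parts,
\begin{equation}\label{weyl}
|N^{-1}\langle\dG(\hat b)\rangle_\psi-\langle b\rangle_0|\prec\hbar,\qquad
\langle\{A,b\}\rangle_0=\int_\Sigma A\,\cT b\,d\sigma .
\end{equation}

The interaction enters through the self-adjoint operators
\[
g_y=i\hbar^{-1}[w_y,\hat b],\qquad w_y=w(\cdot-y).
\]
Cut the kernel of $\hat b$ with a smooth partition of unity on the scale $\hbar$, indexed by $z\in\hbar\mathbb Z^3$. Each piece lives on $\Lambda_z\times\Lambda_z$, where $\Lambda_z\subset\cS'$ is a cube of side $CM\hbar$ around $z$. A Fourier expansion writes each piece as $\sum\lambda_{kl}|e_k\rangle\langle e_l|$, with normalised plane waves $e_k$ on $\Lambda_z$ and $\sum|\lambda_{kl}|\prec1$. For a suitable constant $\bar w$ depending on $z$ and $y$, we have $\|(w_y-\bar w)e_k\|\prec\hbar(|z-y|+\hbar)^{-2}$. Consequently
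\begin{equation}\label{rank}
g_y=\sum_z\sum_j\mu_{zj}\,|u_{zj}\rangle\langle v_{zj}|,\qquad
\sum_j|\mu_{zj}|\prec k_z(y):=(|z-y|+\hbar)^{-2}.
\end{equation}
Here $u_{zj}$ and $v_{zj}$ are unit vectors supported in $\Lambda_z$; they and $\mu_{zj}$ depend on $y$. Note that $\sum_zk_z(y)\prec N$ and $\int_{\cS'}k_z\prec1$. In particular $\|g_y\|_\tr\prec N$ for all $y$. We prove in Appendix~\ref{appA} that
\begin{equation}\label{comm}
\|Qg_yP\|_\tr\prec\hbar^{-2}\qquad(y\in\cS').
\end{equation}

\section{The error in the equation of motion}\label{err}

Let $b$ be a symbol of size $M$. Put $B=\dG(\hat b)$, $\dot B=i\hbar^{-1}[H,B]$ and $m_\hbar(y)=N^{-1}\Tr Pg_y$.

\begin{prop}\label{eom}
There is a real number $c_b$ such that
\[
\dot B=\dG(\widehat{\cT b})+\dG(m_\hbar)+c_b+R,
\]
where $|\langle R\rangle_\eta|\prec\hbar^{-1+c}$ for every $\eta$ of low energy.
\end{prop}

\begin{proof}
Put $\Phi_y=N^{-1}(\dG(g_y)-\Tr Pg_y)$. Up to an additive constant,
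\begin{equation}\label{split}
\dot B=\dG(i\hbar^{-1}[h,\hat b])+\dG(m_\hbar)+\int\big(a^*(y)\Phi_ya(y)-N\rho(y)\Phi_y\big)\,dy .
\end{equation}
By \eqref{exc}, if $t=1_{\cS'}t1_{\cS'}$ and $\|t\|\prec\hbar$, then
\begin{equation}\label{small}
|\langle\dG(t)\rangle_\eta-\Tr tP|\prec\hbar^{-1+c}.
\end{equation}
In view of \eqref{calc}, we may thus replace $i\hbar^{-1}[h,\hat b]$ by $\widehat{\cT b}$. It remains to estimate the integral in \eqref{split}.

\smallskip
\emph{Step 1: pairs of excitations.}
Put
\[
r(x)^2=\sum_\pi\epsilon_\pi\|a_\pi(x)\eta\|^2,\qquad r_z^2=\int_{\Lambda_z}r^2 .
\]
By \eqref{exc}, both $\int_{\cS'}r^2$ and $\sum_zr_z^2$ are $\prec\hbar^{-1+c}$. Let $u$ be a unit vector supported in $\Lambda_z$. Then $\|a_\pi(u)\eta\|\le\epsilon_\pi^{-1/2}r_z$. Also $\|a_\pi(u)\|\prec\epsilon_\pi^{1/2}$ for every window: this follows from \eqref{win} and $\|u\|_1\prec\hbar^{3/2}$, and it is trivial for the top window.

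Let $u'$ be a unit vector supported in $\Lambda_{z'}$, and let $y\in\cS'$. For all choices of signs,
\begin{equation}\label{pair}
\begin{gathered}
\|a_\pm(u)a_\pm(u')\eta\|\prec r_z+r_{z'},\qquad
\|a_\pm(u)a_\pm(y)\eta\|\prec r(y)+N^{1/2}r_z,\\
\|a_-(y)a_+(y)\eta\|\prec N^{1/2}r(y).
\end{gathered}
\end{equation}
To see this, expand both factors in windows. Let the factor with the larger $\epsilon_\pi$ act on $\eta$, and bound the other by its operator norm. A factor $a_\pi(y)$ from the top particle window is always taken to be the larger one.

\smallskip
\emph{Step 2: the size of $\Phi_y$.}
Write $\Phi_y=\Phi_y^0+\Phi_y^++\Phi_y^-$, where $\Phi_y^0=N^{-1}\dG(Qg_yP+Pg_yQ)$. In the notation of \eqref{rank},
\[
\Phi_y^+=\frac1N\sum\mu_{zj}\,a_+(u_{zj})^*a_+(v_{zj}),\qquad
\Phi_y^-=-\frac1N\sum\mu_{zj}\,a_-(v_{zj})^*a_-(u_{zj}).
\]
Since $\|\dG(t)\|\le\|t\|_\tr$, the bound \eqref{comm} gives $\|\Phi_y^0\|\prec\hbar$.

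Now put $(\Phi_y^\pm)^2$ in normal order. By \eqref{pair}, the expectation of the quartic part is
\[
\prec N^{-2}\sum_{z,z'}k_z(y)k_{z'}(y)(r_z+r_{z'})^2\prec N^{-1}\sum_zk_z(y)r_z^2 .
\]
Its integral over $\cS'$ is $\prec\hbar^2$. The quadratic part is at most $N^{-2}\Tr g_y^2Q\gamma Q$ for the sign $+$, and at most $N^{-2}\Tr g_y^2P(1-\gamma)P$ for the sign $-$. We have
\begin{equation}\label{wdiff}
\|w_x-w_{x'}\|_2=C|x-x'|^{1/2}.
\end{equation}
With Minkowski's inequality and Schur's test this gives $\int g_y^2\,dy\prec\hbar^{-1}1_{\cS'}$. So, by \eqref{exc}, the integral of the quadratic part is $\prec\hbar^3$. Altogether,
\begin{equation}\label{Phi}
\int_{\cS'}\|\Phi_y\eta\|^2\,dy\prec\hbar^2 .
\end{equation}

\smallskip
\emph{Step 3: points $y$ near the observable.}
Let $0\le\theta\le1$ be smooth, supported in $\cS'$, and equal to $1$ for $(3M)^{-1}\le|y|\le3M$. In this step we insert the factor $\theta(y)$ into the integral in \eqref{split}.

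First we replace $N\rho$ by $\rho_P$. Up to a constant, the difference is $N^{-1}\dG(i\hbar^{-1}[U,\hat b])$ with $U=w*(\theta(\rho_P-N\rho))$. By (B), $\|\nabla U\|_\infty\prec\hbar^{-2}$, so \eqref{small} applies.

Next, with $a_\pm=a_\pm(y)$, the anticommutation relations give
\begin{align*}
a^*(y)\Phi_ya(y)-\rho_P(y)\Phi_y={}&a_+^*\Phi_ya_+-a_-^*\Phi_ya_-+2\re(\Phi_ya_-a_+)\\
&-2N^{-1}\re\big(a^*(g_yP\delta_y)a(y)\big)+N^{-1}\langle P\delta_y,g_yP\delta_y\rangle .
\end{align*}
The last term is a number. In the first two terms, $\Phi_y^0$ contributes $\prec\hbar\sum_\pi n_\pi\prec\hbar^{-1+c}$. By \eqref{pair}, the operators $\Phi_y^\pm$ contribute
\[
\prec\frac1N\sum_z\int_{\cS'}k_z(y)\big(r(y)^2+Nr_z^2\big)\,dy\prec\hbar^{-1+c}.
\]
By \eqref{Phi} and \eqref{pair}, the third term contributes
\[
\prec\hbar\Big(N\int_{\cS'}r^2\Big)^{1/2}\prec\hbar^{-1+c}.
\]
The fourth term integrates to $-2\re\dG(t)$, where $t$ is supported in $\cS'\times\cS'$ and
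\[
|t(x,y)|\le\frac{\theta(y)}{N\hbar}\int|\hat b(x,x')|\,|w(x-y)-w(x'-y)|\,|P(x',y)|\,dx' .
\]
We use the Cauchy--Schwarz inequality, \eqref{wdiff}, and $\|P\delta_x\|\prec N^{1/2}$. They show that the integral of $|t|$ in either variable is $\prec(N\hbar)^{-1}\hbar^{1/2}N^{1/2}=\hbar$. Hence \eqref{small} applies again.

\smallskip
\emph{Step 4: the remaining points $y$.}
Let $\theta_1$ be smooth, equal to $1$ for $\frac2{3M}\le|x|\le\frac{3M}2$, and supported where $\frac1{2M}\le|x|\le2M$. Put
\[
f_{y'}(y)=-\frac{1-\theta(y)}{4\pi}\,\Delta_{y'}\big(\theta_1(y')w(y'-y)\big).
\]
This vanishes unless $y'\in\cS'$, and $\|\nabla f_{y'}\|_2+\|\nabla f_{y'}\|_\infty\prec1$. Where $\theta_1=1$ we have $(1-\theta(y))w_y=\int w_{y'}f_{y'}(y)\,dy'$. The same identity therefore holds for $\Phi_y$. Since $f_{y'}$ vanishes on the support of the kernel of $\hat b$, the remaining part of the integral in \eqref{split} equals
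\[
\int_{\cS'}\Phi_{y'}\Big(\dG(f_{y'})-N\int f_{y'}\rho\Big)\,dy' .
\]
By \eqref{Phi} and Lemma~\ref{var}, its expectation is $\prec\hbar\cdot\hbar^{-2+a/2}$.
\end{proof}

\section{The zone near the nucleus}\label{inner}

\begin{lemma}\label{high}
For $f$ as in Theorem~\ref{thm1} and $\Lambda\ge1$, we have $\nu_Z^f([\Lambda,\infty))\le C_f\Lambda^{-3/4}$.
\end{lemma}

\begin{proof}
We may assume $f(0)=0$. Let $0<r\le1$, and let $\chi$ be smooth, equal to $1$ on $B(0,1)$ and supported in $B(0,2)$. Write $f=f_1+f_2$ with $f_1=\chi(\cdot/r)f$. By \eqref{fsum}, \eqref{LT} and H\"older's inequality, $\|V(f_1)\|^2\lesssim r^{6/5}$.

The vector field $X=\nabla f_2$ vanishes on $B(0,r)$. Its derivatives of order $k\ge0$ are $O(r^{-k})$ on $B(0,2r)$ and $O(1)$ elsewhere. Let $\mathcal D=\dG(X\cdot\nabla+\frac12\operatorname{div}X)$ and $\psi_\lambda=e^{\lambda\mathcal D}\psi$. We have $\hH\dG(f_2)\psi=-2\hbar^2\mathcal D\psi$ and $\psi\in H^2$. Therefore
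\[
\|\Omega V(f_2)\|^2=\frac4N\langle\mathcal D\psi,\hH\mathcal D\psi\rangle
=\lim_{\lambda\to0}\frac2{N\lambda^2}\big(\langle\hH\rangle_{\psi_\lambda}+\langle\hH\rangle_{\psi_{-\lambda}}\big).
\]
We change variables along the flow of $X$ and expand in $\lambda$. The terms of first order cancel. In second order, each Coulomb term is bounded by $Cr^{-2}$ times itself. The kinetic terms are bounded by $Cr^{-2}(\Tr(-\hbar^2\Delta\gamma)+\hbar^2N)$; here Hardy's inequality handles the terms of size $\hbar^2r^{-4}1_{B(0,2r)}$. Hence $\|\Omega V(f_2)\|^2\lesssim r^{-2}$.

It follows that $\nu_Z^f([\Lambda,\infty))\lesssim r^{6/5}+(r\Lambda)^{-2}$. Take $r=\Lambda^{-5/8}$.
\end{proof}

\section{The intermediary zone and the Vlasov equation}\label{inter}

We write $V(b+f)=V(\hat b)+V(f)$ for a symbol $b$ and a potential $f$. Put
\[
m=w*\rho[\cT b],\qquad\cL b=\cT b+m .
\]
Thus $\cL b$ is the sum of a symbol and a potential, and $\cT\cL b=\cA\cT b$ on $\Sigma$.

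\begin{prop}\label{lim}
Let $b$ be a symbol of size $M$, and let $A,A'$ be sums of a symbol and a potential of size $M$. For $1\le\Lambda\le\hbar^{-1}$,
\begin{gather}
\big\|1(\Omega\le\Lambda)\big(i\Omega V(b)-V(\cL b)\big)\big\|\prec\Lambda^{1/2}\hbar^c,\label{inter1}\\
\big|\re\langle V(A),V(A')\rangle-(\cT A,\cT A')_\cV\big|\prec\hbar^c .\label{inter2}
\end{gather}
\end{prop}

\begin{proof}
We first compare $m_\hbar$ with $m$. We have $m_\hbar=w*s_\hbar$, where $s_\hbar$ is the density of $i(N\hbar)^{-1}[\hat b,P]$. When (B) is inserted into the two terms of the commutator, the leading parts cancel. So $|s_\hbar|\prec1_{\cS'}$. For a test function $\chi$, (B) and the second formula in \eqref{weyl} give
\[
\Big|\int\chi\,\big(s_\hbar-\rho[\cT b]\big)\Big|
=\Big|\frac1N\Tr\big(Pi\hbar^{-1}[\chi,\hat b]\big)-\langle\{\chi,b\}\rangle_0\Big|\prec\hbar\|\chi\|_{C^2}.
\]
Splitting $\nabla w$ smoothly at the radius $r=\hbar^{1/5}$, we find
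\begin{equation}\label{mm}
\|\nabla(m_\hbar-m)\|_\infty\prec r+\hbar r^{-4}=2\hbar^{1/5}.
\end{equation}

\emph{Proof of \eqref{inter1}.} We have $\dot B\psi=i\Omega B\psi$. All unit vectors in the range of $\Pi=1(\Omega\le\Lambda)$ have low energy. Proposition~\ref{eom} therefore gives $\|\Pi R\Pi\|\prec\hbar^{-1+c}$, and
\[
(N\hbar^2)^{-1/2}\|\Pi\hH^{1/2}R\psi\|\le\hbar^{1/2}(\Lambda\hbar)^{1/2}\|\Pi R\Pi\|\prec\Lambda^{1/2}\hbar^c .
\]
The constant $c_b$ drops out because $\hH\psi=0$. By \eqref{fsum} and \eqref{mm}, we may replace $m_\hbar$ by $m$.

\emph{Proof of \eqref{inter2} for two symbols.} By polarisation it suffices to consider
\begin{equation}\label{dc}
\|V(b)\|^2=\frac1{2N}\big\langle i\hbar^{-1}[\dot B,B]\big\rangle_\psi .
\end{equation}
By \eqref{calc}, \eqref{weyl} and \eqref{mm}, the one-body terms of $\dot B$ contribute $\frac12\int_\Sigma\cL b\,\cT b\,d\sigma=\|\cT b\|_\cV^2$, with an error $\prec\hbar^c$. We must show that $|\langle[R,B]\rangle_\psi|\prec\hbar^{-2+c}$.

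We begin with the rough bound
\begin{equation}\label{crude}
\|[B,\dot B]\|+\|[B,[B,R]]\|\prec N .
\end{equation}
For the one-body terms this is clear. The two-body term of $\dot B$ is $N^{-1}\sum_{i\ne j}(g_{x_j})_i$. Taking commutators with $B$ only multiplies each summand by factors $\hat b_i$ and $\hat b_j$. For fixed $j$, antisymmetry in the other variables bounds the sum over $i$ by a multiple of $\sup_y\|g_y\|_\tr\prec N$. This proves \eqref{crude}.

Now let $\psi_\lambda=e^{i\lambda B}\psi$. By \eqref{crude}, $\langle\hH\rangle_{\psi_\lambda}\prec\lambda^2\hbar N$. So $\psi_\lambda$ has low energy for $|\lambda|\le\hbar$. Let $c_1$ be the exponent in Proposition~\ref{eom}. Taylor's formula for $\langle R\rangle_{\psi_\lambda}$ gives
\[
|\langle[R,B]\rangle_\psi|\prec\lambda^{-1}\hbar^{-1+c_1}+\lambda N\qquad(0<\lambda\le\hbar).
\]
The choice $\lambda=\hbar^{1+c_1/2}$ gives the required bound.

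\emph{The other cases.} For a potential $f$, the operator $i\hbar^{-1}[H,\dG(f)]$ is exactly the one-body operator with symbol $\cT f$. The mixed version of \eqref{dc}, with \eqref{calc} and \eqref{weyl}, then gives the value $\frac12\int_\Sigma\cT f\,\cT b\,d\sigma$. This equals $(\cT f,\cT b)_\cV$, because $\rho[\cT f]=0$.

For two potentials we use \eqref{fsum} and $\|\cT f\|_\cV^2=\int|\nabla f|^2\rho$. Cut off the integral in \eqref{fsum} smoothly at the radius $L=\hbar^{-1/3}$. By Proposition~\ref{coer}, replacing $\rho_\psi/N$ by $\rho$ inside costs $\prec L^{3/2}\hbar$. Both densities have mass one, so their masses outside are $\lesssim L^{-3}+L^{1/2}\hbar$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
Fix $t>0$ and $\varepsilon\in(0,1)$, and put $u=(1-t\cA)^{-1}\cT f$. By Lemma~\ref{core} there is a symbol $b$, independent of $Z$, such that $A=f-b+t\cL b$ satisfies
\[
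\|\cT b-u\|_\cV\le\varepsilon,\qquad\|\cT A\|_\cV=\|\cT f-(1-t\cA)\cT b\|_\cV\le\varepsilon .
\]
For fixed $\Lambda$, Proposition~\ref{lim} gives
\[
\big\|1(\Omega\le\Lambda)\big(V(b)-(1-it\Omega)^{-1}V(f)\big)\big\|\le\|V(A)\|+o(1)\le\varepsilon+o(1).
\]
We take the inner product with $V(f)$, and use Lemma~\ref{high} for the frequencies above $\Lambda$. This gives
\[
\Big|\re\langle V(f),V(b)\rangle-\int\frac{d\nu_Z^f(\omega)}{1+t^2\omega^2}\Big|\le C_f\big(\varepsilon+\Lambda^{-3/8}\big)+o(1).
\]
By \eqref{inter2}, the first term tends to $(\cT f,\cT b)_\cV$. This number is within $C_f\varepsilon$ of
\[
(\cT f,u)_\cV=\int\frac{d\nu^f(\omega)}{1+t^2\omega^2}.
\]
Let $Z\to\infty$, then $\Lambda\to\infty$, then $\varepsilon\to0$. We conclude that the integrals of $(1+t^2\omega^2)^{-1}$ converge for every $t>0$. These integrals determine a finite measure on $[0,\infty)$. The measures $\nu_Z^f$ have bounded mass by \eqref{fsum}, and they are tight by Lemma~\ref{high}. The theorem follows.
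\end{proof}

\section{The outer zone and Bloch's rule}\label{outer}

From now on $f=n\cdot x$. Weak convergence alone does not control $\ln\omega$ near $\omega=0$. The idea of the next lemma is that a displacement of the electrons in a distant shell creates a uniform field in the interior. The interior part of the dipole is therefore a time derivative, up to a term that lives in the shell.

\begin{lemma}\label{low}
There is $\delta>0$ such that $\nu_Z([0,\kappa])\lesssim\kappa$ for $Z^{-\delta}\le\kappa\le1$.
\end{lemma}

\begin{proof}
Let $s=\kappa^{-1/3}$. Fix a radial function $\vartheta\ge0$, not identically zero, in $C_0^\infty(\{1<|x|<2\})$. Fix also a real radial function $\chi$ whose Fourier transform lies in $C_0^\infty$, such that $\chi(\xi)\ge\frac12$ for $|\xi|^2\le\sup|x|^4\varphi(x)$. Put $Y(x)=n\cdot x/|x|^3$ and
\[
b=-\lambda_s^{-1}\vartheta(x/s)\,\chi(s^2\xi)\,\xi\cdot\nabla Y,\qquad
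\lambda_s=\int\vartheta(x/s)\chi(s^2\sqrt\varphi)\,\rho\,|\nabla Y|^2\,dx\asymp s^{-9}.
\]
This is a symbol of size at most $Cs^C$. By the second formula in \eqref{weyl}, $\rho[\cT b]=\operatorname{div}j$, where
\[
j=\frac2{(2\pi)^3}\int_{|\xi|^2<\varphi}\nabla_\xi b\,d\xi=-\lambda_s^{-1}\vartheta(x/s)\chi(s^2\sqrt\varphi)\,\rho\,\nabla Y .
\]
Hence $m=w*\operatorname{div}j$ is $n\cdot x$ times a radial function. It is harmonic in $B(0,s)$, and $n\cdot\nabla m(0)=-\int\nabla Y\cdot j=1$. So $m=f$ on $B(0,s)$. Moreover $|\operatorname{div}j|\lesssim s^{-1}$, so that $|\nabla m|\lesssim1$ everywhere. It follows that
\[
\|\cT(f-m)\|_\cV^2\lesssim\int_{|x|>s}\rho\lesssim s^{-3}.
\]

On the part of $\Sigma$ where $s<|x|<2s$ we have $|\xi|\asymp s^{-2}$, and this part has measure $O(s)$. There $|b|\lesssim s^4$, and each application of $\cT$ costs a factor $s^{-3}$. Thus
\[
\|\cT b\|_\cV^2\lesssim s^3,\qquad\|\cT^2b\|_\cV^2\lesssim s^{-3},\qquad\|\cT(f-\cL b)\|_\cV^2\lesssim s^{-3}.
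\]
Proposition~\ref{lim} now gives
\begin{align*}
\nu_Z([0,\kappa])^{1/2}&\le\|V(f-\cL b)\|+\|1(\Omega\le\kappa)V(\cL b)\|\\
&\lesssim s^{-3/2}+\kappa s^{3/2}+(s|\ln\hbar|)^C\hbar^c .
\end{align*}
The right-hand side is $O(\kappa^{1/2})$ if $\delta$ is small enough.
\end{proof}

For the very lowest frequencies a rough bound is enough.

\begin{lemma}\label{vlow}
For all $\kappa>0$ we have $\nu_Z([0,\kappa])\lesssim Z^8\kappa$.
\end{lemma}

\begin{proof}
We work in the original units. We first show that the ionisation energy $J$ is at least $cZ^{-2}$. (A bound independent of $Z$ is given in \cite{OA}, but we do not need it.)

Take a ground state with $Z-1$ electrons. Divide $\{L<|x|<2L\}$ into $4Z$ shells of equal thickness. In one of them the expected number of electrons is at most $\frac14$. Multiply the state by $\prod_i\vartheta(x_i)$, where $\vartheta$ vanishes on the middle third of this shell and equals $1$ outside the shell. The squared norm stays above $\frac34$, and the energy rises by $O(Z^2/L^2)$. Now add an electron in a radial state supported in the middle third. Its kinetic energy is $O(Z^2/L^2)$. By Newton's theorem its potential energy is at most $-1/(2L)$. Taking $L=CZ^2$ gives $J\ge cZ^{-2}$.

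For a bounded Lipschitz function $g$, the IMS formula gives
\[
\int|\nabla g|^2\rho_\psi=\sum_i\langle g(x_i)\psi,(H_Z-E_Z)g(x_i)\psi\rangle\ge\int g^2\Big(J-\frac Z{|x|}\Big)\rho_\psi .
\]
Take $g=\min(|x|,L')$ and let $L'\to\infty$. We obtain $\int|x|^2\rho_\psi\lesssim Z^3J^{-2}\lesssim Z^7$. Hence
\[
\nu_Z([0,\kappa])\le\kappa\,\Big\|\sum_in\cdot x_i\,\psi\Big\|^2\lesssim\kappa Z^8.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
The two tail bounds are Lemmas~\ref{low} and~\ref{high}. By Lemmas~\ref{low} and~\ref{vlow}, we have $\nu_Z([0,\omega])\lesssim\min(Z^{-\delta},Z^8\omega)$ for $\omega\le Z^{-\delta}$. So, for fixed $\kappa<\frac12$ and large $Z$,
\[
\int_{[0,\kappa]}|\ln\omega|\,d\nu_Z=|\ln\kappa|\,\nu_Z([0,\kappa])+\int_0^\kappa\nu_Z([0,\omega])\frac{d\omega}\omega
\lesssim\kappa|\ln\kappa|+Z^{-\delta}\ln Z .
\]
Similarly, $\int_{[\Lambda,\infty)}\ln\omega\,d\nu_Z\lesssim\Lambda^{-3/4}\ln\Lambda$ for $\Lambda\ge2$. Together with Theorem~\ref{thm1}, these bounds show that $\ln\omega$ is $\nu$-integrable and that
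\[
\ln\frac{I(Z)}Z=\int\ln\omega\,d\nu_Z\longrightarrow\int\ln\omega\,d\nu .\qedhere
\]
\end{proof}

\appendix

\section{Two one-particle estimates}\label{appA}

Estimates of the first kind below are known for quasimodes \cite{KTZ}, and estimates of the second kind are known for confining potentials \cite{FM}. We prove the versions that we need. Let $\zeta$ be a smooth cut-off, equal to $1$ on $\cS'$ and supported in a shell twice as large.

\begin{proof}[Proof of \eqref{win}]
Let $\epsilon\ge\hbar$, and let $u$ be a unit vector in the range of $1(|h|\le\epsilon)$. Put $v=\zeta u$. The IMS formula, used for $\zeta$ and for a slightly larger cut-off, gives $\|\hbar\nabla v\|^2\prec1+\epsilon$ and $\|hv\|\prec\epsilon$. In polar coordinates centred at $x\in\cS'$, the Morawetz identity reads
\[
\re\langle hv,(\partial_r+r^{-1})v\rangle=2\pi\hbar^2|v(x)|^2+\hbar^2\int\frac{|\nabla v|^2-|\partial_rv|^2}r+\frac12\int(\partial_r\varphi)|v|^2 .
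\]
With Hardy's inequality it gives $\hbar^2|u(x)|^2\prec1+\hbar^{-1}\epsilon(1+\epsilon)^{1/2}$. Therefore
\begin{equation}\label{winA}
\|1(|h|\le\epsilon)\delta_x\|^2\prec N\epsilon(1+\epsilon)^{1/2}.
\end{equation}

It remains to treat the top hole window. Put $K=1-\hbar^2\Delta$. Then
\[
\zeta P=\int_0^\infty e^{-tK}\big([-\hbar^2\Delta,\zeta]+\zeta(\varphi+1)\big)Pe^{th}\,dt .
\]
Since $-\hbar^2\Delta\le2h+C\hbar^{-2}$, we have $\|\hbar^2\nabla P\|\lesssim1$. So the operator following $e^{-tK}$ has norm $\prec1$. Also $\|e^{-tK}\|_{L^2\to L^\infty}\lesssim N^{1/2}t^{-3/4}e^{-t}$. Hence $\|P\delta_x\|^2\prec N$.
\end{proof}

\begin{proof}[Proof of \eqref{comm}]
Let $\tilde w$ be smooth, equal to $w$ for $|x|\ge\hbar$, with $|\nabla^k\tilde w|\lesssim(|x|+\hbar)^{-1-k}$. In the expansion \eqref{rank}, the difference $w-\tilde w$ affects only $\prec1$ cubes. It therefore contributes $\prec\hbar^{-2}$ to the trace norm.

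Let $\tilde g$ be $g_y$ with $\tilde w$ in place of $w$. At the point $(x+\frac{\hbar z}2,x-\frac{\hbar z}2)$ its kernel is
\[
iN\beta(x,z)\int_{-1/2}^{1/2}z\cdot\nabla\tilde w(x-y+t\hbar z)\,dt .
\]
In these variables, the commutator with $-\hbar^2\Delta$ acts as $-2\hbar\nabla_x\cdot\nabla_z$. So the kernel of $[h,\tilde g]$ is $\prec\hbar N(|x-y|+\hbar)^{-3}$, and it has the same support as $\beta$. The $L^1(\R^6)$-norms of the kernels of $\tilde g$ and $[h,\tilde g]$ are thus $\prec1$ and $\prec\hbar$.

For any kernel $t$ supported in $\cS'\times\cS'$,
\[
\|\pi t\pi'\|_\tr\le\|t\|_{L^1}\sup_{\cS'}\|\pi\delta_x\|\,\sup_{\cS'}\|\pi'\delta_x\| .
\]
If $\pi$ and $\pi'$ are the lowest particle and hole windows, this gives $\|\pi\tilde g\pi'\|_\tr\prec N\hbar$. Now split the top particle window into further dyadic windows. For every other pair of a particle window and a hole window,
\[
\pi\tilde g\pi'=\int_0^\infty e^{-th}\pi[h,\tilde g]\pi'e^{th}\,dt .
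\]
By \eqref{win} and \eqref{winA},
\[
\|\pi\tilde g\pi'\|_\tr\prec N\hbar\,\frac{(\epsilon_\pi\epsilon_{\pi'})^{1/2}(1+\epsilon_\pi)^{1/4}}{\max(\epsilon_\pi,\epsilon_{\pi'})}.
\]
Since $\epsilon_{\pi'}\le1$, the sum over all pairs is $\prec N\hbar=\hbar^{-2}$.
\end{proof}

\section{The linearised Vlasov operator}\label{appB}

On $\Sigma$ we have $|x\times\xi|^2\le|x|^2\varphi(x)$, and the right-hand side tends to zero at the origin and at infinity. The sets $\Sigma_\varepsilon=\Sigma\cap\{|x\times\xi|\ge\varepsilon\}$ are therefore compact. They are invariant under the Hamiltonian flow of $e$, and their union $\Sigma'$ has full measure. The flow preserves $\sigma$, so its generator $\cT$ is skew-adjoint on $L^2(\Sigma)$. The space $C_0^\infty(\Sigma')$ is dense and invariant under the flow. It is therefore a core for every power of $\cT$.

The Cauchy--Schwarz inequality gives $|\rho[u]|^2\le\rho[1]\,\rho[|u|^2]$, where $\rho[1]=\sqrt\varphi/(2\pi^2)\lesssim\min(|x|^{-1/2},|x|^{-2})$. Hence
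\[
\||x|\rho[u]\|_2+\||x|^{1/4}\rho[u]\|_2\lesssim\|u\|_{L^2(\Sigma)} .
\]
By Hardy's inequality, $1\le G\le C$. So $G^{1/2}\cT G^{1/2}$ is skew-adjoint on $L^2(\Sigma)$, which means that $\cA$ is skew-adjoint in $\cV$.

Since $\rho\lesssim|x|^{-3/2}$, the Stein--Weiss inequality \cite{SW} gives
\[
\|\cT(G-1)u\|^2=2\int\rho\,|\nabla w*\rho[u]|^2\lesssim\||x|^{1/4}\rho[u]\|_2^2\lesssim\|u\|^2 .
\]
This holds first on $C_0^\infty(\Sigma')$, and then everywhere because $\cT$ is closed. Thus $\cA-\cT$ is bounded, and the two operators have the same domain and equivalent graph norms.

\begin{lemma}\label{core}
Let $t>0$ and $u=(1-t\cA)^{-1}\cT f$. There are symbols $b_k$ such that $\cT b_k\to u$ and $\cA\cT b_k\to\cA u$ in $\cV$.
\end{lemma}

\begin{proof}
The function $\cT f$ is the limit of $\cT(1_{\Sigma_\varepsilon}f)$ as $\varepsilon\to0$. So $u=\cT f+t\cT Gu$ lies in the closure of the range of $\cT$. It also lies in the domain of $\cT$. By the spectral theorem, $u$ is a limit in graph norm of vectors $\cT v$ with $v\in D(\cT^2)$. We may take $v$ real and in the core $C_0^\infty(\Sigma')$.

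Extend $v$ to a function in $C_0^\infty((\R^3\setminus\{0\})\times\R^3)$. Multiply its Fourier transform in $\xi$ by an even cut-off of large radius. This gives symbols in the sense of Section~\ref{loc}, with fixed support in $x$, which converge to $v$ in $C^2$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BWF} J.~A. Ball, J.~A. Wheeler and E.~L. Firemen, \emph{Photoabsorption and charge oscillation of the Thomas--Fermi atom}, Rev. Mod. Phys. \textbf{45} (1973).

\bibitem{BNPSS} N. Benedikter, P.~T. Nam, M. Porta, B. Schlein and R. Seiringer, \emph{Bosonization of fermionic many-body dynamics}, Ann. Henri Poincar\'e \textbf{23} (2022).

\bibitem{BPS} N. Benedikter, M. Porta and B. Schlein, \emph{Mean-field evolution of fermionic systems}, Comm. Math. Phys. \textbf{331} (2014).

\bibitem{Be} H. Bethe, \emph{Zur Theorie des Durchgangs schneller Korpuskularstrahlen durch Materie}, Ann. Phys. \textbf{397} (1930).

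\bibitem{Bl} F. Bloch, \emph{Bremsverm\"ogen von Atomen mit mehreren Elektronen}, Z. Phys. \textbf{81} (1933).

\bibitem{CHN} M.~R. Christiansen, C. Hainzl and P.~T. Nam, \emph{On the effective quasi-bosonic Hamiltonian of the electron gas: collective excitations and plasmon modes}, Lett. Math. Phys. \textbf{112} (2022).

\bibitem{FS93} C. Fefferman and L.~A. Seco, \emph{Aperiodicity of the Hamiltonian flow in the Thomas--Fermi potential}, Rev. Mat. Iberoamericana \textbf{9} (1993).

\bibitem{FS94} C. Fefferman and L.~A. Seco, \emph{On the Dirac and Schwinger corrections to the ground-state energy of an atom}, Adv. Math. \textbf{107} (1994).

\bibitem{FS95} C. Fefferman and L.~A. Seco, \emph{The density in a three-dimensional radial potential}, Adv. Math. \textbf{111} (1995).

\bibitem{FM} S. Fournais and S. Mikkelsen, \emph{An optimal semiclassical bound on commutators of spectral projections with position and momentum operators}, Lett. Math. Phys. \textbf{110} (2020).

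\bibitem{GS} G.~M. Graf and J.~P. Solovej, \emph{A correlation estimate with applications to quantum systems with Coulomb interactions}, Rev. Math. Phys. \textbf{6} (1994).

\bibitem{HPR} C. Hainzl, M. Porta and F. Rexze, \emph{On the correlation energy of interacting fermionic systems in the mean-field regime}, Comm. Math. Phys. \textbf{374} (2020).

\bibitem{Iv12} V. Ivrii, \emph{Asymptotics of the ground state energy of heavy molecules and related topics}, arXiv:1210.1132.

\bibitem{Iv19} V. Ivrii, \emph{Microlocal Analysis, Sharp Spectral Asymptotics and Applications I}, Springer, 2019.

\bibitem{IS} V. Ivrii and I.~M. Sigal, \emph{Asymptotics of the ground state energies of large Coulomb systems}, Ann. of Math. \textbf{138} (1993).

\bibitem{KLS} D.~A. Kirzhnits, Yu.~E. Lozovik and G.~V. Shpatakovskaya, \emph{Statistical model of matter}, Sov. Phys. Usp. \textbf{18} (1975).

\bibitem{KTZ} H. Koch, D. Tataru and M. Zworski, \emph{Semiclassical $L^p$ estimates}, Ann. Henri Poincar\'e \textbf{8} (2007).

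\bibitem{Li} E.~H. Lieb, \emph{Thomas--Fermi and related theories of atoms and molecules}, Rev. Mod. Phys. \textbf{53} (1981).

\bibitem{LS} E.~H. Lieb and B. Simon, \emph{The Thomas--Fermi theory of atoms, molecules and solids}, Adv. Math. \textbf{23} (1977).

\bibitem{NS} H. Narnhofer and G.~L. Sewell, \emph{Vlasov hydrodynamics of a quantum mechanical model}, Comm. Math. Phys. \textbf{79} (1981).

\bibitem{OA} OpenAI, \emph{Uniform excess charge for Coulomb molecules and the outer radius of neutral atoms}, preprint (2026), github.com/openai/math.

\bibitem{So} T.~\O. S\o rensen, \emph{The large-$Z$ behavior of pseudorelativistic atoms}, J. Math. Phys. \textbf{46} (2005).

\bibitem{SW} E.~M. Stein and G. Weiss, \emph{Fractional integrals on $n$-dimensional Euclidean space}, J. Math. Mech. \textbf{7} (1958).

\end{thebibliography}

\end{document}
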